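\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\def\step#1#2{\par\medskip\noindent{\underline{\it Step~#1.}}\emph{ #2}\par\nobreak\noindent\ignorespaces}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\H{\mathcal H}
\def\eps{\varepsilon}
\def\mm{\mathfrak m}
\DeclareMathOperator{\dist}{dist}

\title[Approximation in the neo-Hookean energy]{Diffeomorphic Approximation of Three-Dimensional Sobolev Homeomorphisms in the Neo-Hookean Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46E35, 74B20}
\keywords{Ball--Evans problem, approximation, Lavrentiev phenomenon}

\begin{document}

\begin{abstract}
Let $\Omega\subseteq\R^3$ be a bounded Lipschitz domain and let $f\in W^{1,2}(\Omega,\R^3)$ be a homeomorphism with the boundary values of a diffeomorphism, such that $J_f>0$ and $\log J_f\in L^m$. We construct diffeomorphisms $f_k$ with the same boundary values such that $f_k\to f$ in $W^{1,2}$ and $\log J_{f_k}\to\log J_f$ in $L^m$. Hence the compressible neo-Hookean energy with logarithmic volumetric term has no Lavrentiev gap between homeomorphisms and diffeomorphisms.
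\end{abstract}

\maketitle

\section{Introduction}

In dimensions two and three every homeomorphism is a uniform limit of piecewise affine homeomorphisms, by classical results in geometric topology (see~\cite{Moise}). Nonlinear elasticity needs much more than this. A deformation of a body $\Omega\subseteq\R^3$ is an injective map $f$, and its energy is
\begin{equation}\label{energy}
\int_\Omega W(Df)\,dx\,,
\end{equation}
where $W(A)$ is infinite for $\det A\le0$ and blows up as $\det A\to0^+$. A basic example, widely used in computations~\cite{BW}, is the compressible neo-Hookean density
\begin{equation}\label{neo}
W(A)=\frac\mu2\big(|A|^2-3\big)-\mu\log\det A+\frac\lambda2(\log\det A)^2\,,\qquad \mu>0,\ \lambda\ge0\,.
\end{equation}

Ball~\cite{Ball}, crediting Evans, asked whether Sobolev homeomorphisms can be approximated by smooth or piecewise affine ones. The question behind this is whether~\eqref{energy} has a minimizing sequence made of such maps. If it does not, then neither conforming finite elements nor arguments based on smooth competitors can reach the infimum. Such a gap is called a Lavrentiev phenomenon, and it does occur between other natural classes of elastic deformations~\cite{Cav,FHM,AKM,BHMR}.

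For the Sobolev norm, the Ball--Evans problem is now settled in the physical dimensions. In the plane it was solved by Iwaniec, Kovalev and Onninen~\cite{IKO} for $1<p<\infty$, and by Hencl and Pratelli~\cite{HP} for $p=1$. In dimension three it was solved in two recent preprints of OpenAI~\cite{O1,O2}. In dimension $n\ge4$ there are counterexamples for $p<[n/2]$, see~\cite{HV,CHT}.

These positive results do not give minimizing sequences. Convergence in $W^{1,p}$ allows the approximating maps to compress a small set arbitrarily, so their energies may diverge. Approximation in energy is stated as a separate problem in~\cite[Open problem~4]{H}, already for planar model functionals. It is known for planar bi-Lipschitz maps~\cite{DP} and for piecewise affine maps in dimension three~\cite{CDV}. We know of no result for general three-dimensional homeomorphisms and an energy which blows up under compression. We prove the following one.

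\begin{thm}\label{main}
Let $\Omega\subseteq\R^3$ be a bounded Lipschitz domain, let $f_0$ be an orientation preserving smooth diffeomorphism defined near $\overline\Omega$, and let $1\le m<\infty$. Let $f\in W^{1,2}(\Omega,\R^3)$ be a homeomorphism of $\overline\Omega$ onto $f_0(\overline\Omega)$ such that $f=f_0$ on $\partial\Omega$, $J_f>0$ a.e.\ and $\log J_f\in L^m(\Omega)$. Then there are smooth diffeomorphisms $f_k:\overline\Omega\to f_0(\overline\Omega)$, each equal to $f_0$ near $\partial\Omega$, such that
\[
\|f_k-f\|_{W^{1,2}(\Omega)}+\|\log J_{f_k}-\log J_f\|_{L^m(\Omega)}\to0\,.
\]
If $f_0$ is affine, one can also take the $f_k$ to be finitely piecewise affine homeomorphisms.
\end{thm}

By Vitali's convergence theorem, this answers the question on minimizing sequences for a class of energies which contains~\eqref{neo}.

\begin{cor}\label{nogap}
Let $W$ be infinite on $\{\det A\le0\}$ and continuous on $\{\det A>0\}$, where, for some $c>0$,
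\[
c\big(|A|^2+|\log\det A|^m\big)-\frac1c\le W(A)\le\frac1c\big(1+|A|^2+|\log\det A|^m\big)\,.
\]
Then $W(Df_k)\to W(Df)$ in $L^1(\Omega)$ in Theorem~\ref{main}. In particular, \eqref{energy} has the same infimum over Sobolev homeomorphisms with boundary values $f_0$ as over smooth diffeomorphisms with these boundary values.
\end{cor}

If $f$ maps null sets to null sets, then $\int J_f=\int J_{f_k}$, so that also $J_{f_k}\to J_f$ in $L^1$. For such $f$ we then get convergence for the polyconvex densities $a|A|^2+b\det A-c\log\det A$ as well. Our proof does not cover other Sobolev exponents, a blow-up like $(\det A)^{-a}$, or superlinear growth in $\det A$.

Let us compare our techniques with earlier ones. The division into good and bad cubes of a generic grid follows~\cite{HP}. The theorem of~\cite{O1} is used once, to obtain a first approximation with no control on the Jacobian. We also share three devices with~\cite{O1}: measuring lengths and areas by intersections with a generic triangulation of the target, which goes back to~\cite{FF}, parametrizing faces conformally, and filling cubes radially. Our cut-and-paste moves come from the theory of normal surfaces~\cite{Haken}. The new point is a quantitative simplification of an arbitrarily tangled grid, which leaves room in the target for all the material.

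\subsection{Brief description of the proof}

On most cubes of a fine grid $f$ is almost affine, and there we make it affine. The other cubes carry little energy, so on them we may lose a constant factor. The estimate for $|Df|^2$ has to be linear. For the Jacobian, because of the logarithm, it is enough to have a lower bound which is \emph{polynomial} in local quantities.

In Section~\ref{sect2} we fill a cube, given an embedding of its boundary. The cost depends on how close the embedded surface comes to itself. Thus we need an embedding of the faces of the grid whose sheets are polynomially separated.

This is built in Section~\ref{sect3}. In each cell of a triangulation of the target we shrink the configuration almost to a point, and we join it to the walls of the cell by cones. This removes knotting inside the cells from the estimates. One difficulty remains: an edge may cross a wall inside a huge number of very thin nested tubes, and widening them would cost too much area. Retracting all the tubes is not possible either, since it might gather too much material in one place. We therefore fix a sparse set of anchors and retract only the tubes which enclose no anchor. The number of remaining tubes turns out to be polynomially bounded.

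In Section~\ref{sect4} we straighten the grid in the good cubes and conclude.

\subsection{Preliminaries and notation}

We write PL for ``finitely piecewise affine on compact sets'', $B(x,r)$ for balls, and $\|A\|$ for the operator norm. For a Lipschitz map $h$ defined on a surface or on a solid, $J_h$ is the factor by which it changes areas or volumes. We fix $m$ and set $\psi(t)=\log^m(e+t)$.

The letter $K$ denotes large constants depending only on $m$. It may change from line to line, and it is also used as an exponent. The letter $C$ denotes constants which may depend on the objects already fixed, but not on the small parameter under consideration. We shall constantly use that
\[
\psi(s+t)+\psi(st)\le K\big(\psi(s)+\psi(t)\big)\,,\qquad 1\le\psi(t)\le K(1+\sqrt t)\,.
\]
Besides elementary PL topology~\cite{RS} and classical facts on conformal maps, we use the following results.
\begin{enumerate}[(T1)]
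\item A $W^{1,2}$ homeomorphism between bounded domains of $\R^3$ is a $W^{1,2}$ limit of smooth diffeomorphisms~\cite[Theorem~1.1]{O1}.
\item A PL homeomorphism of a domain in $\R^3$ can be approximated by smooth diffeomorphisms, uniformly and with convergence in $L^q$ of the derivatives of the maps and of their inverses, for any $q<\infty$~\cite[Theorem~A]{CDV}. The construction is local, and is needed only near the simplices along which the map is not affine.
\item A bi-Lipschitz map of a planar square which is PL on the boundary is a limit, uniformly and in $W^{1,2}$, of PL homeomorphisms with the same boundary values and with bounded bi-Lipschitz constants~\cite{DP}.
\item A PL sphere in $\R^3$ bounds a PL ball (Alexander's theorem, see~\cite{Moise}).
\item If a homeomorphism is smooth and nondegenerate on each cell of a finite complex, then its affine interpolations on suitable fine subdivisions are homeomorphisms, and their derivatives converge uniformly~\cite{Wh}.
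\item A triangulated disc in which no interior edge joins two boundary vertices can be drawn with straight edges in a triangle, with any three given boundary vertices as corners (Tutte's theorem, in the form of~\cite{Fl}).
\end{enumerate}

\section{Extension from the boundary of the cube\label{sect2}}

Let $P$ be either a PL ball in $\R^3$ or a disc made of flat polygons. Let $\partial P$ be divided into convex pieces $s$ of diameter at most $1$, and let $\nu$ be the inner normal. We call $\delta:\partial P\to[0,\infty)$ a \emph{thickness} if two conditions hold. First, $\delta=\eta_s\dist(\cdot,\partial s)$ on each piece, with a slope $\eta_s\in(0,1]$. Second, the segments $\{y+t\nu:0<t\le2\delta(y)\}$ are pairwise disjoint and lie in the interior of $P$; in the case of a disc they must lie in the polygon adjacent to $s$.

Let $\widehat P$ be $P$ with the cylinder $\partial P\times[0,1]$ attached along $\partial P\times\{0\}$. We define $F_0:\widehat P\to P$ by
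\begin{equation}\label{F0}
F_0(y,t)=y+\tfrac23(1-t)\delta(y)\nu\,,\qquad F_0(y+t\nu)=y+\tfrac23\big(t+\delta(y)\big)\nu
\end{equation}
on the cylinder and on the above segments respectively, and as the identity elsewhere. This map fails to be injective only where $\delta=0$.

\begin{lemma}\label{collar}
For every small $\tau>0$ there is a bi-Lipschitz homeomorphism $F:\widehat P\to P$ such that $F(y,1)=y$, $|DF|\le C$, $J_F\ge\tau/C$, and $F=F_0$ outside a set of measure $C\tau$.
\end{lemma}
\begin{proof}
For a PL function $u\ge0$ on $\partial P$ let $P_u=P\cup\{(y,t):0\le t\le u(y)\}$. The map
\begin{equation}\label{stretch}
(y,t)\mapsto\big(y,t\max\{\delta(y),\tau\}\big)
\end{equation}
sends $\widehat P$ onto $P_{\max\{\delta,\tau\}}$. Next, for each $y$ we compress the outer segment of length $\delta(y)$, together with the inner normal segment of length $2\delta(y)$, linearly onto the inner one, and we translate what lies above. This is a PL homeomorphism onto $P_u$ with $u=(\tau-\delta)^+$. Finally we repeat the compression with $u$ in place of $\delta$, using the fibers of a fixed PL collar of $\partial P$ in place of the normals. The last map moves only points within distance $C\tau$ of the boundaries of the pieces. The composition of the three maps is as required.
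\end{proof}

Since $\tau\psi(C/\tau)\to0$, the exceptional set will give a negligible contribution, and we can compute with $F_0$.

\begin{thm}\label{extension}
Let $Q$ be a unit cube, let $\varphi:\partial Q\to\R^3$ be a PL embedding, and let $\delta$ be a thickness for the ball $P$ bounded by $\varphi(\partial Q)$. Then $\varphi$ extends to a PL homeomorphism $h:Q\to P$ such that
\begin{equation}\label{ext}
\int_Q|Dh|^2+\psi\Big(\frac1{J_h}\Big)\,dx\le K\int_{\partial Q}|D\varphi|^2+\psi\Big(\frac1{\delta(\varphi)J_\varphi}\Big)\,d\H^2\,.
\end{equation}
\end{thm}
\begin{proof}
Let $Q$ be centered at $0$. By (T4) there is a PL homeomorphism $\Phi:Q\to P$ extending $\varphi$. For small $\eps$ we set
\[
h(x)=F\big(\Phi(x/\eps)\big)\quad(x\in\eps Q)\,,\qquad h(tx)=F\Big(\varphi(x),\frac{t-\eps}{1-\eps}\Big)\quad(x\in\partial Q,\ \eps\le t\le1)\,.
\]
We let $\tau\to0$ first. On $\eps Q$ we have $|Dh|\le C/\eps$ and $J_h\ge1$, so this cube contributes at most $C\eps$. On the rest of $Q$, \eqref{F0} gives
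\[
|Dh(tx)|\le K\big(1+|D\varphi(x)|/t\big)\,,\qquad J_h(tx)\ge\delta(\varphi(x))J_\varphi(x)/K\,.
\]
The volume element is comparable to $t^2\,dt\,d\H^2$, so~\eqref{ext} holds for small $\eps$. The only factors of $h$ which are not PL are~\eqref{stretch} and the passage to the coordinates $(x,t)$. We replace them by interpolations as in (T5), which does not change the boundary values.
\end{proof}

\section{Extension in the bad cubes\label{sect3}}

Let $X$ be the union of the faces of the unit cubes with vertices in $\Z^3$, and let $\Gamma$ be the union of their edges. The words vertex, edge and face always refer to this grid, or to its image under the embedding being considered.

\begin{definition}\label{regular}
Let $M\ge10$ be an integer and let $G:X\to\R^3$ be a PL embedding which is the identity outside a bounded set. Suppose that all but finitely many vertices have been declared \emph{regular}. For each of them we require an affine map $L$, with coefficients in $M^{-20}\Z$ and $\|DL\|,\|DL^{-1}\|\le M$, such that
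\begin{equation}\label{flat}
G=L\ \text{ on }X\cap B(v,200M^2)\,,\qquad G^{-1}\big(B(G(v),100M)\big)\subseteq B(v,200M^2)\,.
\end{equation}
A cube is \emph{fixed} if it has a regular vertex, and \emph{free} otherwise. The vertices, edges and faces of free cubes are also called free. A \emph{whisker} at a vertex $v$ is a polygonal arc which starts at $G(v)$ and is otherwise disjoint from $G(X)$. Its other endpoint is its \emph{tip}.
\end{definition}

The next theorem is the main step of the paper. It makes no assumption on how the grid is knotted, or on how close its parts come to each other.

\begin{thm}\label{bad}
In the setting of Definition~\ref{regular}, let numbers $\lambda_v\ge M$ be given for the free vertices, with the following properties.
\begin{enumerate}[\rm(a)]
\item There are pairwise disjoint measurable sets $S_v\subseteq B(G(v),\lambda_v)$ with $|S_v|\ge1/\lambda_v$.
\item If $B(v,\lambda_v)$ contains no regular vertex, then $v$ has a whisker of length at most $\lambda_v$ whose tip $y_v$ satisfies
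\[
\int_{G(X)\cap B(y_v,1)}|y-y_v|^{-2}\,d\H^2(y)\le\lambda_v\,.
\]
These whiskers are pairwise disjoint and miss the balls $B(G(v'),100M)$ with $v'$ regular.
\end{enumerate}
Then there is a PL homeomorphism $h$ of $\R^3$, equal on each fixed cube to the affine extension of $G$, such that
\begin{equation}\label{goal}
\sum_{Q\ \rm free}\int_Q|Dh|^2+\psi\Big(\frac1{J_h}\Big)\,dx\le KE\,,
\end{equation}
where
\[
E=\sum_{e\ \rm free}\H^1(G(e))^2+\sum_{\sigma\ \rm free}\H^2(G(\sigma))+\sum_{v\ \rm free}\psi(\lambda_v)\,.
\]
\end{thm}

\begin{proof}
We shall change the embedding several times and keep calling it $G$. Notice that there are at most $E$ free vertices.

\step{1}{The anchors and the function $\Lambda$.}
Go through the vertices to which (b) applies, in order of increasing $\lambda_v$. Select $v$ whenever $B(v,\lambda_v)$ misses the balls already selected. All the vertices in $B(v,\lambda_v/2)$ are free, so the sum of $\lambda_v^3$ over the selected vertices is at most $KE$.

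We keep only the whiskers of the selected vertices and regard them as additional free edges. This enlarges $X$ and $\Gamma$ to $X^+$ and $\Gamma^+$. The selected vertices and the regular ones are called \emph{anchored}. The \emph{anchors} are the tips of the whiskers and the images of the regular vertices. A free vertex $v$ is within distance $2\lambda_v$ of an anchored vertex, and any other vertex is within distance $2$ of one.

For a free edge $e$ let $\ell_e=1+\H^1(G(e))$, and let $v_e$ be a vertex of $e$. Define
\[
\ell^*(v)=\max_e\,\ell_e\,(1+|v-v_e|)^{-2}\,.
\]
Then $\sum_e\ell_e^2+\sum_v\ell^*(v)^2\le KE$, and
\begin{equation}\label{paths}
\text{a path of $j$ edges through $v$ has an image of length at most }(j+M+\ell^*(v))^K\,.
\end{equation}
We measure how crowded the target is by
\[
\Lambda(y)=K_0M+\sum_e\ \sum_{q\,:\,q\cap G(e)\ne\emptyset}\ell^*(v_e)\,\big(1+\dist(y,q)\big)^{-4}\,.
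\]
Here $e$ runs over the free edges, $q$ runs over the unit cubes of the integer grid in the target, and $K_0$ is an absolute constant, large enough for Steps~2 and~3. Since $G(e)$ meets at most $K\ell_e$ cubes, we have
\begin{gather}
\Lambda(y)\le(1+|y-y'|)^4\Lambda(y')\,,\qquad\int_{\R^3}(\Lambda-K_0M)\le KE\,,\label{Lam}\\
\sum_{e\,:\,G(e)\cap B(y,10)\ne\emptyset}\ell^*(v_e)\le K\Lambda(y)\,.\label{crowd}
\end{gather}

\step{2}{Removal of the concentrations of length.}
Put $\rho=\Lambda^{-6}$. We want to arrange that
\begin{equation}\label{spread}
\text{the free edges have total length at most $K$ in every ball }B(y,10\rho(y))\,.
\end{equation}
For a unit cube $q$ of the target let $\Lambda_q$ be the integer part of $\Lambda$ at its center. Divide the concentric cube $5q$ into closed cubes of side $\Lambda_q^{-4}$. Call one of them \emph{heavy} if the free edges have length more than $1$ in it. By~\eqref{crowd} there are at most $K\Lambda_q$ heavy cubes. Let $H_{q,i}$ be the projection of their union on the $i$-th axis, so that $|H_{q,i}|\le K\Lambda_q^{-3}$. Take a smooth partition of unity $\chi_q$, supported in the cubes $2q$ and with $|D\chi_q|\le K$, and define
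\[
\Pi_i(y)=y_i-\sum_q\chi_q(y)\,(1-\Lambda_q^{-1})\,\big|H_{q,i}\cap(-\infty,y_i)\big|\,,\qquad i=1,2,3\,.
\]
Up to an error $K\Lambda^{-3}$, the matrix $D\Pi$ is diagonal with entries between $1/(K\Lambda)$ and $1$. Its symmetric part is then positive definite, so $\Pi$ is a homeomorphism, and
\[
|\Pi(y)-y|\le1\,,\qquad\|D\Pi\|\le2\,,\qquad\|D\Pi^{-1}\|\le K\Lambda\,.
\]
If $v$ is regular, then $B(G(v),100M)$ contains no heavy cube by~\eqref{flat}. Hence $\Pi$ is the identity on $B(G(v),50M)$.

The set $\Pi^{-1}(B(y,10\rho(y)))$ has diameter at most $K\Lambda^{-5}$, so it meets at most $K$ of the small cubes. Those which are not heavy contain length at most $K$. At the remaining points $\|D\Pi\|\le K/\Lambda$, while the length there is at most $K\Lambda$ by~\eqref{crowd}. Thus $\Pi\circ G$ satisfies~\eqref{spread}.

We make $\Pi$ PL by (T5) and replace $G$ by $\Pi\circ G$. The previous estimates persist up to constants, with radius $9$ in~\eqref{crowd}. The integral in (b), taken over $B(y_v,10\rho(y_v))$, is now at most $K\Lambda(y_v)^2\lambda_v$.

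\step{3}{Choice of a triangulation of the target.}
The function $\rho$ has a small Lipschitz constant. Subdividing a Whitney family of dyadic cubes, we get a triangulation of $\R^3$ into tetrahedra of bounded shape, with diameters between $\rho/K$ and $\rho$. We call its tetrahedra \emph{cells}, its triangles \emph{walls}, its edges \emph{bars} and its vertices \emph{nodes}. Each node can be moved within a ball of radius $\rho/K$ without spoiling these properties.

The \emph{rod} of an anchor is a segment which joins it to a node of the cell containing it. For a wall, bar or rod $s$, let $\rho_s$ be the value of $\rho$ at one of its nodes. A \emph{puncture} is a point where a free edge meets a wall. Let $m_{e,w}$ be the number of punctures of $e$ in $w$, and let
\[
m_w=\sum_em_{e,w}\,,\qquad b_e=\sum_w\rho_wm_{e,w}\,.
\]
A \emph{crossing} is a point where a free face meets a segment $s$ which is a bar or the rod of a tip. Its \emph{weight} is $\rho_s^2$, and $\omega$ denotes the total weight. We claim that the nodes can be placed so that the triangulation and the rods of the tips are in general position with respect to $G(X^+)$, and
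\begin{equation}\label{counts}
m_w\le K/\rho_w\ \text{ for every wall }w\,,\qquad\sum_eb_e^2\le KE\,,\qquad\omega\le KE\,.
\end{equation}

We first place, one at a time, the nodes within distance $3M$ of the image of a regular vertex. Near such a node $G(X)$ consists of at most three planes, so general position only requires the node to avoid at most $K$ planes. We can therefore choose it with rational coordinates of common denominator at most $K/\rho$. The simplices which contain one of these nodes meet only straight edges and flat faces, each at most once, so their contributions satisfy~\eqref{counts}.

Finitely many nodes remain. Suppose for a moment that they are independent and uniformly distributed in their balls. We average over translations of a wall $w$ with three such nodes. The mean of $\rho_wm_{e,w}$ is then at most $K$ times the length of $G(e)$ in a ball of radius $5\rho_w$ around $w$. Similarly, the mean weight on a bar is at most $K$ times the area of the free faces near it. Projecting radially from a tip $y_v$, we see that the mean weight on its rod is at most $K\rho^2\Lambda^2\lambda_v\le K\lambda_v$. By~\eqref{spread}, the mean of $m_w$ is at most $K/\rho_w$.

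We now place these nodes one at a time. Each is uniformly distributed among those positions which multiply the conditional mean of $m_w$ by at most $K$, for every wall $w$ containing the node. By Markov's inequality these positions fill at least half of its ball. The first estimate in~\eqref{counts} then always holds. Moreover, the joint law of any $j$ nodes is at most $2^j$ times the uniform one. Hence the mean of $\omega$ is at most $KE$, and the mean of $b_e$ is at most $K\ell_e$.

To estimate $b_e^2$, expand it as a sum over pairs of walls. The pairs without a common node contribute at most $K\ell_e^2$ to the mean, by comparison with independent nodes. The other pairs contribute at most $Kb_e$, because $\rho_wm_w\le K$. Thus some choice of the nodes satisfies~\eqref{counts}, and general position holds almost surely.

\step{4}{Two moves which remove loops.}
The intersection of $G(X^+)$ with a wall is called its \emph{trace}. It consists of finitely many points of $\Gamma^+$, of arcs ending at these points or on the bars, and of closed curves, which we call \emph{loops}. A loop $c$ bounds a disc $D_c'$ in its wall and a disc $D_c$ in the interior of a face. The \emph{complexity} of a closed part of $G(X)$ is the pair formed by the weight of its crossings and the number of its loops. We order these pairs lexicographically.

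\emph{First move.} Suppose that $D_c\cap D_c'=c$, and that the ball $B_c$ bounded by $D_c\cup D_c'$ contains no anchor. Take a thin collar $D_c'\times[0,1]$ on the outer side of $B_c$, in which $G(X^+)$ is a product. Its union with $B_c$ is a PL ball, which is attached to the rest of $G(X^+)$ only along $D_c'\times\{1\}$. We map this ball onto $D_c'\times[1/2,1]$ by a PL homeomorphism fixing $D_c'\times\{1\}$. The result is a new embedding of $X^+$. The punctures, crossings and loops in $B_c$ have disappeared, and no new ones have been created.

\emph{Second move.} Suppose that two loops $c_1,c_2$ bound an annulus in a wall whose interior misses the trace, and that $D_{c_1}$ has smaller complexity than $D_{c_2}$. In particular $c_2\not\subseteq D_{c_1}$. We replace $D_{c_2}$ by the annulus followed by a parallel copy of $D_{c_1}$, and we put the annulus in general position so that it leaves at most one loop. This does not affect $\Gamma^+$.

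Each move lowers the total complexity, and the weights belong to a fixed finite set. So after finitely many moves neither applies. The anchors have not moved, and~\eqref{counts} still holds. We need two more properties.

First, for a regular vertex $v$ let $R_v$ be the union of the cells which meet $B(G(v),10M)$. Initially no disc $D_c$ or $D_c'$ meets $R_v$, because flat faces have no loops, and both moves preserve this. Since $R_v$ is connected and contains an anchor, it misses the balls used in the first move. Thus nothing has changed in $R_v$.

Second, consider a path in $\Gamma^+$ ending at an anchor. If it meets a ball $B_c$ used in the first move, then it crosses $D_c'$, so it already visits the cell containing the collar. Consequently,
\begin{equation}\label{nomove}
\text{a path in $\Gamma^+$ ending at an anchor visits no new cell.}
\end{equation}

\step{5}{Estimate for the number of remaining loops.}
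Let $p_v$ be the position of the vertex $v$ before Step~4. Let $\Lambda'(y)$ be obtained by adding to $\Lambda(y)$, for each remaining crossing $z$, its weight times $(1+|y-z|)^{-4}$. Then~\eqref{Lam} holds also for $\Lambda'$. Averaging over $S_v$ and using (a), we get
\[
\psi(\Lambda'(p_v))\le K\psi(\lambda_v)+K\int_{S_v}(\Lambda'-K_0M)\,.
\]
Let $\lambda_v^*$ be the least $t\ge M$ such that, in every ball centered at $v$, at most half of the vertices $v'$ are free with $\lambda_{v'}>t$. The maximal inequality gives $\#\{\lambda^*_v>t\}\le K\#\{\lambda_v>t\}$ for $t\ge M$. Therefore the numbers $\mu_v=\lambda_v^*+\ell^*(v)+\Lambda'(p_v)$ satisfy
\begin{equation}\label{mu}
\sum_{v\ \rm free}\psi(\mu_v)\le KE\,.
\end{equation}
By~\eqref{paths} and~\eqref{nomove}, for each free vertex
\begin{equation}\label{near}
|G(v)-p_v|\le\mu_v^K\,.
\end{equation}
At least half of the vertices of any ball centered at $v$ are within distance $2\lambda_v^*$ of an anchored vertex. So $B(v,Kj\lambda_v^*)$ contains more than $j$ anchored vertices for every $j\ge1$, and by~\eqref{paths}
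\begin{equation}\label{many}
\text{more than $j$ anchors lie within distance $(j+\mu_v)^K$ of }p_v\,.
\end{equation}

Define
\[
n(y)=\min_{v\ \rm free}\big(\mu_v+|y-p_v|\big)\,,
\]
so that $\Lambda'\le n^5$. When we consider a simplex, or a polygon inside it, $n$ stands for the value of this function at one of its points. By the definition of $\Lambda'$, at most $(n+R)^K$ crossings lie within distance $R$ of a wall. In particular a wall contains at most $n^K$ arcs. We claim that
\begin{equation}\label{loops}
\text{every wall $w$ contains at most $n^K$ loops.}
\end{equation}

Call a loop $c\subseteq w$ \emph{minimal} if $D_c$ contains no other loop of $w$. The discs $D_c$ of the minimal loops are pairwise disjoint. For a minimal loop we have $D_c\cap D_c'=c$, since the other components of $D_c\cap w$ are arcs which reach $\partial w$. As the first move does not apply, $B_c$ contains an anchor.

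The graph $\Gamma^+$ can leave $B_c$ only through punctures in $w$. So at most $m_w$ lines of the grid meet $B_c$. It follows that $B_c$ contains at most $m_w^2$ vertices and at most $m_w^2+m_w$ anchors. An anchor in $B_c$ is then joined to a puncture in $w$ by a path of at most $m_w^2+2$ edges. This puncture was present before Step~4, so by~\eqref{paths} and~\eqref{crowd} the anchor is within distance $n^K$ of $w$. By~\eqref{many} there is also an anchor outside $B_c$ within distance $n^K$ of $w$.

Join these two anchors through their rods and a chain of bars, staying within distance $n^K$ of $w$. This path meets $\partial B_c$ and misses $D_c'$, so it meets $D_c$. The intersection point is a crossing, because the rods of regular vertices lie in the sets $R_v$. Different minimal loops give different crossings. Hence there are at most $n^K$ minimal loops.

Every loop of $w$ surrounds a puncture. Otherwise some loop $c$ would have no trace inside $D_c'$, the ball $B_c$ would miss the connected unbounded graph $\Gamma^+$, and the first move would apply. We group the loops according to the set of punctures that they surround. These sets are nested or disjoint, so there are at most $2m_w$ groups. Two consecutive loops of a group bound an annulus whose interior misses the trace. Since the second move does not apply, all the discs $D_c$ of a group have the same complexity. So none of them contains another, and they are disjoint. Each contains a minimal loop, and~\eqref{loops} follows.

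\step{6}{Every edge can be made to cross a wall.}
We discard the whiskers, but we keep counting their punctures in $m_w$. Suppose that a cell $q$ contains a whole edge, and let $Z$ be the component of $\Gamma\cap G^{-1}(q)$ containing that edge. Then $q$ is not a cell of any $R_v$, and $Z$ reaches some wall $w$ of $q$.

Take small links in $X$ around the vertices of $Z$. Join them by arcs running in the faces alongside the edges contained in $Z$, and join one of them to $w$ in the same way. A maximal tree of the resulting graph meets every edge contained in $Z$. A thin regular neighborhood $N$ of this tree in $q$ is a ball attached to $w$ along a disc. We push $N$ through $w$ by an ambient PL homeomorphism, so that the trace in that disc is replaced by the trace on the rest of $\partial N$.

We do this for all such components. No loop is created, and each edge gains at most four punctures. As in Step~5, a cell contains at most $n^K$ vertices. Hence each trace still has at most $n^K$ arcs and loops, and~\eqref{near} and the last two estimates in~\eqref{counts} remain true. Now every edge crosses a wall.

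\step{7}{Definition of the embedding $G_\kappa$.}
Call a cell \emph{frozen}, together with its walls and bars, if it meets $B(G(v),2M)$ for a regular vertex $v$. The faces of the fixed cubes meet only frozen cells, and these cells will not be modified.

Call a point $y$ \emph{simple} if its coordinates are rational with a common denominator at most $n(y)^K$. By Step~3 and Definition~\ref{regular}, in a frozen cell $G(X)$ consists of convex polygons with simple vertices. We move the remaining nodes slightly to simple points, by a map which is affine on the cells. On each bar which is not frozen, we move the crossings to equally spaced positions.

Let $w$ be a wall which is not frozen. Its trace is a subcomplex of a PL triangulation of $w$ with at most $n^K$ curvilinear triangles. After a barycentric subdivision, (T6) redraws this triangulation with straight edges. Through each vertex draw the parallel to one side of $w$, and mark its intersections with the edges. Make the parallels equally spaced, make the marked points on each of them equally spaced, and join the marked points by segments as before. The resulting drawing is equivalent to the original one, and it has at most $n^K$ segments with simple endpoints. We shrink it towards the barycenter of $w$, dividing by an integer at most $n^K$, so that its length becomes at most $\rho_w$. Then we join its ends by segments to the corresponding crossings on $\partial w$.

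The new trace is the image of the old one under a PL homeomorphism of $w$ which extends the maps chosen on the bars. We extend these homeomorphisms to the cells by coning, and we compose $G$ with the result. If $k_w$ is the number of crossings on $\partial w$, the trace on any wall of a cell which is not frozen now has length at most $K\rho_w(k_w+m_w)$.

Let $\kappa>0$ be small. For each cell $q$ which is not frozen, let $\kappa q$ be its homothetic copy with respect to the barycenter. We put in $\kappa q$ the homothetic copy of $G(X)\cap q$, and we join it to the trace on $\partial q$ by radial segments. Since $G(X)$ is a product near $\partial q$, the result is the image of a PL embedding $G_\kappa$ of $X$. We call its parts inside the sets $\kappa q$ the \emph{cores}. Thus $G_\kappa(X)$ is divided into convex \emph{pieces} of three kinds: polygons in the frozen cells, trapezoids, and polygons in the cores.

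As $\kappa\to0$, each free edge $e$ tends to a polygonal curve of length $l_e\le K(\ell_e+b_e)$, and $l_e>0$ by Step~6. The trapezoids have total area at most $K\sum\rho_w^2(k_w+m_w)\le K(\omega+\sum b_e)$. So for small $\kappa$
\begin{equation}\label{size}
\sum_{e\ \rm free}l_e^2+\sum_{\sigma\ \rm free}\H^2(G_\kappa(\sigma))\le KE\,.
\end{equation}

In the limit, the pieces outside the cores become polygons with at most $K$ simple vertices. By Cramer's rule their sides, angles and inradii are at least $n^{-K}$. Moreover, such a piece $s$ satisfies
\begin{equation}\label{sep}
\dist\big(y,G_\kappa(X)\setminus s\big)\ge n^{-K}\dist(y,\partial s)\qquad\text{for }y\in s\,.
\end{equation}
Indeed, let $s'$ be another limit polygon nearby. The $\ell^\infty$ distance to $s'$ is piecewise affine on the limit of $s$, with simple break points. At each of these points it is either $0$ or at least $n^{-K}$, and it vanishes only on a convex subset of the boundary. This gives~\eqref{sep} for the distance to $s'$. For the distance to a core, observe that a trapezoid leaves the plane of the corresponding wall of $\kappa q$ at an angle at least $1/K$. For the pieces of the cores, \eqref{sep} holds with $1/C$ in place of $n^{-K}$, by scaling.

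We let $\delta$ be one tenth of the right-hand side of~\eqref{sep}. It is a thickness for each of the balls bounded by the spheres $G_\kappa(\partial Q)$.

\step{8}{Conformal parametrization of a face.}
We parametrize each free edge outside the cores as its limit curve is parametrized at constant speed $l_e$. On the remaining intervals, whose lengths are proportional to $\kappa$, we use rescaled copies of fixed PL parametrizations. On the faces of the fixed cubes we keep the affine map, which agrees with this choice.

Let $\sigma$ be any other free face, let $v$ be one of its vertices, let $\Sigma=G_\kappa(\sigma)$, and let $l$ be the sum of the four lengths $l_e$. Form $\widehat\Sigma$ as in Section~\ref{sect2}. Using the parametrizations of the edges, give the cylinder the flat metric of height $l$ in which the part above $e$ has width $l_e$. The cylinder is attached isometrically except along the cores. There we correct its metric within distance $\kappa/2$, by rescaled copies of fixed piecewise flat metrics. Then $\widehat\Sigma$ is a piecewise flat disc.

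Delete the cores from $\widehat\Sigma$ and keep the component containing the cylinder. As $\kappa\to0$ it tends to a piecewise flat disc $\widehat\Sigma_0$, in which each of its holes has become a corner point $o_j$. Conversely, $\widehat\Sigma$ is obtained from $\widehat\Sigma_0$ by replacing the discs of radius $\kappa$ around the points $o_j$ with other discs $\Delta_j$. The area of $\Delta_j$ need not be small, because a core may surround a large part of the face.

We give $\widehat\Sigma$ the conformal structure of its metric, with the following change. Around a corner point of $\widehat\Sigma_0$ with total angle $\alpha$, take polar coordinates $(t,\phi)$, and use $te^{2\pi i\phi/\alpha}$ as the conformal coordinate for $t<t_0$. At the points $o_j$ we do this only for $\kappa<t<t_0$. Since $n^{-K}\le\alpha\le n^K$, we can take $t_0=n^{-K}$ so small that the regions $\{t<2t_0\}$ are disjoint and miss the outer half of the cylinder, and that $(\alpha+1/\alpha)^2t_0^2$ is less than the area of an adjacent piece. We make the same change at the corner points inside the discs $\Delta_j$, with $t_0=\kappa/C$.

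Let $\theta$ be a conformal map of $\widehat\Sigma$ onto the unit disc. It is bi-Lipschitz, because so are the conformal charts. By the choice of $t_0$,
\begin{equation}\label{dir}
\int|D\theta^{-1}|^2\le K\big(\H^2(\Sigma)+l^2\big)+C\kappa^2\,.
\end{equation}
Let $\Delta_j'$ be $\Delta_j$ together with the annulus $\{\kappa<t<2\kappa\}$. We claim that
\begin{equation}\label{koebe}
|D\theta|\le n^K\ \text{ outside the }\Delta_j'\,,\qquad|D\theta|\le C/\kappa\ \text{ in }\Delta_j'\,,\qquad|\theta(\Delta_j')|\le C\kappa^2\,.
\end{equation}
On the cylinder, $n$ is evaluated at the base point. To prove this, recall Carleman's inequality for the modulus of an annulus. It shows that, around $o_j$, the region inside the circle of radius $t\in(\kappa,t_0)$ has an image of area at most $\pi(t/t_0)^2$. This gives the last estimate and, by the mean value inequality, the first one for $2\kappa<t<t_0/2$. Every other point outside the $\Delta_j'$ is the center of an $n^K$-bi-Lipschitz conformal chart of radius $n^{-K}$. Every point of $\Delta_j'$ is the center of a $C$-bi-Lipschitz chart of radius $\kappa/C$. Since $|\theta|\le1$, Cauchy's estimate gives the rest of~\eqref{koebe}.

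We now adjust the boundary values. Normalize $\theta$ so that a point at three quarters of the height of the cylinder goes to $0$. The outer half of the cylinder is conformally a fixed annulus. By reflection and compactness of normalized univalent maps, $1/K\le l\,|D\theta|\le K$ on the boundary. So there is a $K$-bi-Lipschitz map $\zeta$ of $\sigma$ onto the disc such that $\theta^{-1}\circ\zeta$ has constant speed on $\partial\sigma$.

A piecewise linear map of the outer circle of the cylinder, with slopes $4l_e/l$, turns this parametrization into the one prescribed on the edges. We interpolate linearly between this map and the identity across the outer half of the cylinder. By~\eqref{near}, this gives a $K$-Lipschitz homeomorphism $T$ of $\widehat\Sigma$ with $J_T\ge(\mu_v+l)^{-K}$.

Finally, choose a thickness for the disc $\Sigma$, with slopes $n^{-K}$ outside the cores and $1/C$ in the cores. We take them so small that the points of the normal segments are closer to their base than to the other sides of their piece. With the map $F$ of Lemma~\ref{collar}, define
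\[
\varphi=F\circ T\circ\theta^{-1}\circ\zeta:\sigma\to\Sigma\,.
\]

\step{9}{Estimate for the parametrization.}
We claim that, if first $\kappa$ and then $\tau$ are chosen small enough,
\begin{equation}\label{face}
\int_\sigma|D\varphi|^2+\psi\Big(\frac1{\delta(\varphi)J_\varphi}\Big)\le K\big(\H^2(\Sigma)+l^2+\psi(\mu_v)\big)\,.
\end{equation}
The exceptional set of Lemma~\ref{collar} is again negligible. For the term $\psi(1/\delta(\varphi))$ this follows from $J_F\ge\tau/C$, by splitting the set according to whether $\delta(\varphi)\ge\tau^4$. So we compute with $F_0$.

The map $F_0$ is $K$-Lipschitz, except on the rectangles of the cylinder above the cores. There it is $C$-Lipschitz, the area is at most $C\kappa$, and $T\circ\theta^{-1}\circ\zeta$ is $C$-quasiconformal. Hence~\eqref{dir} gives the estimate for $|D\varphi|^2$.

The disc $\widehat\Sigma$ is divided into the pieces of $\Sigma$ and the rectangles above the segments of $\partial\Sigma$. For any of these sets $s$ let $n_s=\mu_v+l+\dist(F_0(s),p_v)$. By~\eqref{F0} and~\eqref{sep},
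\[
\delta(F_0)\,J_{F_0}\ge n_s^{-K}\dist(\cdot,\partial s)^3\qquad\text{on }s\,,
\]
with $1/C$ in place of $n_s^{-K}$ in the cores and above them.

Let $\mm$ be the image of the area of $\sigma$ under $T\circ\theta^{-1}\circ\zeta$. Then $J_\varphi$ is $J_{F_0}$ divided by the density of $\mm$. Let $\mathcal N$ be the union of the $\Delta_j'$ and of the rectangles above the cores. By~\eqref{koebe}, the density is at most $n_s^K$ on $s\setminus\mathcal N$ and at most $C\kappa^{-2}$ on $\mathcal N$, and $\mm(\mathcal N)\le C\kappa$.

Suppose that $s$ has inradius $\eps$ and that a measure $\mm'$ on $s$ has density at most $d\ge1$. Then
\[
\int_s\psi\Big(\frac1{\dist(\cdot,\partial s)}\Big)\,d\mm'\le K\psi(d/\eps)\,\mm'(s)+K\H^2(s)\,.
\]
Indeed, the points within distance $\eps/d^2$ of $\partial s$ have area at most $K\H^2(s)/d^2$, while the integral of $\psi(\eps/\dist(\cdot,\partial s))^2$ over $s$ is at most $K\H^2(s)$. So Cauchy--Schwarz handles these points, and the bound at the other points is immediate.

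We apply this inequality separately inside and outside $\mathcal N$. Inside we have $\eps\ge\kappa/C$, and outside $\eps\ge n_s^{-K}$. Summing over $s$, we get
\[
\int_\sigma\psi\Big(\frac1{\delta(\varphi)J_\varphi}\Big)\le K\int_\sigma\psi\big(\mu_v+l+|\varphi-p_v|\big)+K\big(\H^2(\Sigma)+l^2\big)+C\kappa\,\psi(C/\kappa)\,.
\]
By~\eqref{near} we have $|\varphi(v)-p_v|\le\mu_v^K$. The Poincar\'e inequality gives
\[
\int_\sigma|\varphi-\varphi(v)|^2\le K\Big(1+l^2+\int_\sigma|D\varphi|^2\Big)\,.
\]
This proves~\eqref{face}. For a free face which belongs to a fixed cube, \eqref{face} follows directly from~\eqref{sep}, since $\varphi$ is affine with $J_\varphi\ge M^{-2}$.

\step{10}{Definition of $h$ and conclusion.}
By (T3), applied in a PL chart of $\Sigma$, we can make each $\varphi$ PL without changing it on $\partial\sigma$. Estimate~\eqref{face} persists, because the bi-Lipschitz constants stay bounded and $\psi(1/\delta)\in L^2(\Sigma)$. We now have a PL embedding $\varphi$ of $X$. We extend it affinely to the fixed cubes, and by Theorem~\ref{extension} to the free ones. The resulting map $h$ satisfies~\eqref{goal} by~\eqref{face}, \eqref{size} and~\eqref{mu}.

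For each cube $Q$ the set $X\setminus\partial Q$ is connected and unbounded, so its image misses the ball $h(Q)$. The interiors of these balls are therefore distinct components of $\R^3\setminus\varphi(X)$, and $h$ is injective. Since $h$ is the identity outside a bounded set, it is an orientation preserving homeomorphism of $\R^3$.
\end{proof}

\section{Proof of Theorem~\ref{main}\label{sect4}}

Replacing $f$ by $f_0^{-1}\circ f$, we may assume that $f_0$ is the identity. We extend $f$ by the identity to $\R^3$. We then conjugate it with the flow, for a short time, of a smooth vector field which points into $\Omega$ along $\partial\Omega$. This changes $f$ in $W^{1,2}$, and $\log J_f$ in $L^m$, as little as we wish. So we may assume that $f$ is the identity outside a compact set $S\subseteq\Omega$.

\subsection{The Lebesgue cubes}

We need to know that $f$ is almost affine on a cube, and also that little energy from elsewhere enters its image. For a map $g$, a compact set $U$ and an affine map $L$, we set
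\[
d(g,U,L)=\int_U|g-L|^2+|Dg-DL|^2\,dx+\int_{g^{-1}(L(U))\setminus U}1+|Dg|^2\,dx\,.
\]
This is upper semicontinuous in $g$ under $W^{1,2}$ convergence on a bounded domain. Let $f_r(x)=f(rx)/r$.

\begin{lemma}\label{lebesgue}
Let $N\ge1$. For almost every $x$ the following holds. If $U_r$ is a cube of side $N$ containing $x/r$, and $L_r(x')=f(x)/r+Df(x)(x'-x/r)$, then
\[
d(f_r,U_r,L_r)+\int_{U_r}|\log J_{f_r}-\log J_f(x)|^m\to0\qquad\text{as }r\to0\,.
\]
\end{lemma}
\begin{proof}
All terms but the second integral in $d$ tend to $0$ by Lebesgue's theorem and the $L^2$ differentiability of Sobolev maps. The area formula holds for $f$ on a set $X_0$ of full measure. Since $J_f>0$, null sets have null preimages. Moreover, the image of the measure $(1+|Df|^2)\,dx$ has density $\big((1+|Df|^2)/J_f\big)\circ f^{-1}$ on $f(X_0)$, and $0$ elsewhere. For almost every $x$, the point $f(x)$ is a Lebesgue point of this density, so
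\[
\int_{f_r^{-1}(L_r(U_r))}1+|Df_r|^2\to N^3\big(1+|Df(x)|^2\big)\,.
\]
The integral over $U_r\cap f_r^{-1}(L_r(U_r))$ has the same limit, and the claim follows.
\end{proof}

\subsection{How to recognize a straight grid}

Let $g$ be a PL homeomorphism defined on a large cube $\mathcal Q$, and let $U\subseteq\mathcal Q$ be a finite union of cubes. The \emph{depth} of a point is its distance from the complement of $U$. Choose $a\in[0,1]^3$ and $z\in[0,1/10]^3$ independently and uniformly. We consider the cubes of the grid $\Z^3+a$ contained in $\mathcal Q$, together with the segments $[v,v+z]$ in them. We keep the notation $X$ for the union of the faces, and $\Gamma^+$ for the union of the edges and of these segments.

Given an affine map $L$ and $\xi\in[0,1/10]^3$, the \emph{dual box} of a vertex $v$ is
\[
q_v=L\big(v+\xi+[-1/2,1/2]^3\big)\,.
\]
Each of its twelve one-dimensional sides is crossed by $L(\sigma)$ for exactly one face $\sigma$. Each of its six two-dimensional sides is crossed by $L(e)$ for exactly one edge $e$. We call $q_v$ \emph{standard} if it contains $g(v)$, is in general position, and satisfies the following: each one-dimensional side meets $g(X)$ in a single point, which lies on the corresponding $g(\sigma)$, and each two-dimensional side meets $g(\Gamma^+)$ in a single point, which lies on the corresponding $g(e)$.

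\begin{lemma}\label{standard}
For every $M$ and $U$ there is $\eta>0$, unchanged when $U$ is translated, with the following property. Suppose that $\|DL\|,\|DL^{-1}\|\le M$ and $d(g,U,L)<\eta$. Then, with probability at least $1-M^{-10}$, there is $\xi$ for which the dual boxes of all vertices of depth at least $2$ are standard. Moreover, the average of $\H^1(g(X)\cap\partial q_v)$ over those of depth at most $M^3$ is at most $KM$.
\end{lemma}
\begin{proof}
We compose with $L^{-1}$, and write $o(1)$ for quantities which tend to $0$ with $\eta$. By Fubini's theorem and Markov's inequality, with probability at least $1-M^{-10}$ the integrals defining $d$ are $o(1)$ also when taken over $X$ and over $\Gamma^+$. Then $g$ is uniformly $o(1)$-close to the identity on the edges contained in $U$. Let
\[
Z=\{x\in U:|g(x)-x|>1/100\}\cup\big(g^{-1}(U)\setminus U\big)\,.
\]
The area of $g(Z\cap X)$ and the length of $g(Z\cap\Gamma^+)$ are $o(1)$. So, for $\xi$ outside a set of measure $o(1)$, the lines through the one-dimensional sides miss the first set, and the planes through the two-dimensional sides miss the second. Each side can then be met only by its own face or edge.

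The orthogonal projection of $g(\sigma)$ on the plane of $\sigma$ has area at most $1+o(1)$, counted with multiplicity. By degree theory it covers $\sigma$ up to area $o(1)$. So the multiplicity is $1$ outside a set of area $o(1)$. The same argument applies to the edges. Hence all the boxes are standard for $\xi$ outside a set of measure $o(1)$.

By the coarea inequality, the mean in $\xi$ of each length $\H^1(g(X)\cap\partial q_v)$ is at most $K$. In the original coordinates this becomes $KM$, and we conclude by Markov's inequality.
\end{proof}

\subsection{The proof of Theorem~\ref{main}}

\begin{proof}[Proof of Theorem~\ref{main}]
We choose in turn a large integer $M$, a small $r$ and a first approximation $g$. In this proof $C$ depends only on $f$, $\Omega$ and $m$.

\step{I}{Choice of the scale and of $g$.}
Let $N=M^{10}$ and
\[
\beta=M^{-7}+\big|\big\{\|Df\|+\|(Df)^{-1}\|>M-1\big\}\big|\,,\qquad\Theta=1+|Df|^2+\psi(1/J_f)\,.
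\]
Since $\psi(\|Df\|+\|(Df)^{-1}\|)\le K\Theta$ and $\Theta\in L^1(\Omega)$, we have
\begin{equation}\label{beta}
\psi(M)\,\beta\to0\qquad\text{as }M\to\infty\,.
\end{equation}
The \emph{blocks} are the cubes of the grid $N\Z^3$ which meet $S/r$. Let $\eta\le1$ be given by Lemma~\ref{standard} for a block. A block $U$ is \emph{good} if there is an orientation preserving affine map $L$, with $\|DL\|,\|DL^{-1}\|\le M-1$, such that
\begin{equation}\label{good}
d(f_r,U,L)+\int_U|\log J_{f_r}-\log\det DL|^m<\eta\,.
\end{equation}
By Lemma~\ref{lebesgue}, for small $r$ the other blocks have total volume at most $\beta r^{-3}$. We also require $10Nr<\min\{1,\dist(S,\partial\Omega)\}$.

Let $\mathcal Q$ be a cube of volume at most $Cr^{-3}$, made of cubes of the grid $N\Z^3$, which contains the $1/r$-neighborhood of $\Omega/r$. Let $U_0$ be the closure of the complement of the blocks in $\mathcal Q$. With $L$ the identity, we have $d(f_r,U_0,L)=0$.

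By (T1) and (T5) there is a PL homeomorphism $g$ on $\mathcal Q$, so close to $f_r$ in $W^{1,2}$ that Lemma~\ref{standard} applies to $U_0$ and to all good blocks, and that
\[
\int_{\mathcal Q}|Dg-Df_r|^2\le1\,,\qquad\big|\{J_g<J_{f_r}/2\}\big|\le M^{-10}\,.
\]
With probability at least $1/2$, the conclusion of Lemma~\ref{standard} holds for $U_0$, and $J_g\ge J_{f_r}/2$ at all the points $v+z$. We consider only such pairs $(a,z)$. We call \emph{patches} the set $U_0$ and those good blocks for which the conclusion of the lemma holds. Translating both the domain and the target, we write the grid as $\Z^3$.

\step{II}{Straightening of the grid in the patches.}
For each patch choose an affine map $L'$ with coefficients in $M^{-20}\Z$, such that $\|DL'-DL\|\le KM^{-20}$ and $|L'-L|\le KM^{-10}$ on the patch. For $U_0$ take the identity. Call a dual box \emph{deep} if its vertex has depth at least $10M^2$.

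The graph $\Gamma^+$ remains connected when a vertex is removed together with its segment $[v,v+z]$. Hence a standard box contains the image of no other vertex, and it meets the image of no other segment $[v',v'+z]$. The $4M$-neighborhood of a deep box is covered by standard boxes of the same patch. It follows that deep boxes of different patches are disjoint.

On a two-dimensional side of a deep box, $g(X)$ consists of loops and of four arcs which join the point of $g(\Gamma^+)$ to the four one-dimensional sides. We remove the loops, starting from the innermost ones in the side. Each time we replace the disc which the loop bounds in its face by the disc which it bounds in the side, pushed slightly off. Each new disc has area at most $KM$ times the length of its loop. After this, $\partial q_v$ cuts off from $X$ a conical neighborhood of $v$. The rest of $X$ is connected, so it lies outside $q_v$.

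We replace the part inside each deep box $q_v$ by the cone from $L'(v)$ over a new trace. A two-dimensional side which belongs to only one deep box is called \emph{outer}, and it keeps its trace. On the one-dimensional sides not contained in an outer side, we replace the point of $g(X)$ by the point of $L'(X)$. On each two-dimensional side which is not outer, we draw the four segments from the point of $L'(e)$ to the points on its boundary. In a deep box which touches no outer side, we obtain exactly $L'(X)$.

For $U_0$ we treat the sides facing $\partial\mathcal Q$ as if they were not outer, and we use the identity beyond them. By connectedness, the parts of $X$ surrounded by the deep part of $U_0$ remain surrounded by its boxes.

We have defined a PL embedding $G$ of the whole grid, which we parametrize by $L'$ on the faces lying in boxes that touch no outer side. We declare regular the vertices of depth at least $M^3$ in a patch, where for $U_0$ the depth is now measured from the blocks. Then Definition~\ref{regular} is satisfied for large $M$.

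A free vertex lies either in a block which is not a patch, or within distance $2M^3$ of the boundary of a block. So the expected number of free vertices is at most $C\beta r^{-3}$. The modifications have increased the squared lengths of the free edges and the areas of the free faces only near the outer sides. By Lemma~\ref{standard}, their sum is at most twice the corresponding sum for $g$, plus $KM^2\cdot CM^{-7}r^{-3}$.

\step{III}{The numbers $\lambda_v$.}
Define
\[
u_v(z)=\H^1\big(g([v,v+z])\big)+\frac1{J_{f_r}(v+z)}\,,\qquad V(y)=\int_{g(X)\cap B(y,1)}\frac{d\H^2(y')}{|y'-y|^2}\,.
\]
Let $\bar u_v$ be a median of $u_v$ on $[0,1/10]^3$, and let
\[
\lambda_v=K\big(M^4+\bar u_v+u_v(z)+V(g(v+z))\big)\,.
\]
Assumption (a) of Theorem~\ref{bad} holds with
\[
S_v=g\Big(\big\{v+z':\ z'\in[0,1/10]^3,\ u_v(z')\le\bar u_v,\ J_g(v+z')\ge J_{f_r}(v+z')/2\big\}\Big)\,.
\]
Indeed, these sets are disjoint, $|S_v|\ge1/(K\bar u_v)$, and $|G(v)-g(v)|\le2M$.

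A vertex in a patch has a regular vertex within distance $M^4$. For any other free vertex we take $g([v,v+z])$ as its whisker. It misses all standard boxes, so it stays at distance more than $1$ from everything added in Step~II. This gives assumption (b).

\step{IV}{Estimate for $E$.}
We estimate the expectation of the quantity $E$ of Theorem~\ref{bad} over the admitted pairs $(a,z)$. The terms $\psi(KM^4)$ and the modifications of Step~II contribute at most $C(\psi(M)\beta+M^{-5})r^{-3}$.

At the points $v+z$ we have
\[
\psi(V\circ g)\le K\psi(1/J_{f_r})+K\big((V\circ g)\,J_g\big)^{1/2}\,.
\]
We average first in $z$ and then in $a$, and we use $\int V\le K\H^2(g(X))$. The expected sum of $(V\circ g)J_g$ over all the points $v+z$ is then at most $K\int_{\mathcal Q}|Dg|^2\le Cr^{-3}$. By Cauchy--Schwarz, the square roots contribute at most $C\sqrt\beta\,r^{-3}$.

We have $\psi(\bar u_v)\le2\cdot10^3\int\psi(u_v)$. So each remaining term of $E$ is at most $K$ times an average of $\Theta(r\,\cdot)+|Dg-Df_r|^2$ over edges, faces, segments or points attached to a free vertex. We write $\Theta\le\beta^{-1/2}+\Theta\chi_{\{\Theta>\beta^{-1/2}\}}$. We sum the constant over the free vertices, and the other terms over all vertices. Averaging in $a$, the contribution is at most
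\[
C\sqrt\beta\,r^{-3}+Kr^{-3}\int_{\{\Theta>\beta^{-1/2}\}}\Theta+K\,.
\]
By~\eqref{beta}, we can therefore choose $(a,z)$ so that $r^3E\to0$ as $M\to\infty$.

\step{V}{Conclusion.}
We apply Theorem~\ref{bad}, and we undo the translation and the scaling. This gives a PL homeomorphism $h$ which is the identity outside a compact subset of $\Omega$. The union $\Omega_B$ of the rescaled free cubes has volume at most $r^3E$, and
\[
\int_{\Omega_B}|Dh|^2+|\log J_h|^m\le K\int_{\Omega_B}|Dh|^2+\psi(1/J_h)\le Kr^3E\to0\,.
\]
The corresponding integral for $f$ tends to $0$ because $|\Omega_B|\to0$.

On a fixed cube, either both $h$ and $f$ are the identity, or the cube lies in a good block and $Dh=DL'$. There are at most $Cr^{-3}N^{-3}$ blocks, and $|\log\det DL'-\log\det DL|\le KM^{-19}$. So~\eqref{good} gives
\[
\int_{\Omega\setminus\Omega_B}|Dh-Df|^2+|\log J_h-\log J_f|^m\le CM^{-19}\,.
\]
Together with the Poincar\'e inequality, this proves the theorem for piecewise affine maps.

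Finally we smooth each $h$ by (T2), with $q=6$, keeping it equal to the identity near $\partial\Omega$. The smooth maps $h_j$ converge to $h$ in $W^{1,6}$, and the integrals $\int1/J_{h_j}=\int J_{h_j^{-1}}^2$ are bounded. Hence $\log J_{h_j}\to\log J_h$ in $L^m$, and a diagonal sequence has the required properties.
\end{proof}

\end{document}
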